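\documentclass[11pt,letterpaper]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{conjecture}{Conjecture}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Qp}{\overline{\mathbb Q}_p}
\newcommand{\Om}{\mathcal O}
\newcommand{\HH}{\mathcal H}

\begin{document}

\title[Automorphy of $G_2$-motives]{Rigid local systems and the automorphy of motives of type $G_2$}
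\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dettweiler and Reiter answered a question of Serre by constructing a family $M_t$ of rank seven motives over $\Q$ whose general member has Galois group $G_2$. These motives are known to become automorphic over some finite extension of $\Q$. We prove that a positive proportion of them are automorphic over $\Q$ itself, so that their $L$-functions are entire. The proof joins $M_t$ to a representation induced from a Hecke character, through congruences between rigid local systems.
\end{abstract}

\maketitle

\section{Introduction}

The motives that occur most often in nature have classical Galois groups. In \cite{Serre} Serre asked whether an exceptional group such as $G_2$ can occur. His question has been approached from two sides. Gross and Savin \cite{GS} proposed to start from automorphic forms, and this leads to Galois representations with values in $G_2$ (see \cite{MS}, \cite{Che} and \cite{Dai}). Dettweiler and Reiter \cite{DR2} started from geometry (see \cite{Yun} for a second construction). They used the irreducible local system of rank seven on $U=\mathbb P^1\setminus\{0,1,\infty\}$ whose monodromy at $0$, $1$ and $\infty$ is
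\[
\mathrm{diag}(-1,-1,-1,-1,1,1,1),\qquad J_3\oplus J_2\oplus J_2,\qquad J_7,
\]
where $J_n$ is a unipotent Jordan block of size $n$. Its fibre at $t\in U(\Q)$ comes from a motive $M_t$ (for motivated cycles), whose Galois group is $G_2$ for all $t$ outside a thin set \cite[Theorem 3.3.1]{DR2}. The realizations of $M_t$ form a compatible system
\[
V_{t,p}:\Gal_\Q\to G_2(\Q_p)\subset \mathrm{SO}_7(\Q_p)
\]
with rational traces and Hodge--Tate weights $-3,\ldots,3$. Langlands' reciprocity predicts that the two sides meet.

\begin{conjecture}
For each $t\in U(\Q)$, the system $\{V_{t,p}\}$ is attached to an automorphic representation of $\GL_7(\mathbb A_\Q)$.
\end{conjecture}

The best result so far is \emph{potential} automorphy (Dettweiler \cite{Det}; see also the general theorem of Patrikis and Taylor \cite{PT}). It provides an automorphic form over a totally real field which need not be solvable over $\Q$, and it shows that $L(M_t,s)$ is meromorphic. We know of no $M_t$ with Galois group $G_2$ for which the conjecture, or the holomorphy of $L(M_t,s)$, appears in the literature. Our main result is the following.

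\begin{theorem}\label{thm:main}
There are a positive integer $D$ and a thin set $\Omega\subset\Q$ with the following property. Let $t\notin\Omega$ be a rational number with $0<t<1$ whose denominator is divisible by $D$. Then $\{V_{t,p}\}$ is attached to a self-dual cuspidal automorphic representation $\Pi_t$ of $\GL_7(\mathbb A_\Q)$ of weight $0$.
\end{theorem}

\begin{corollary}\label{coro:main}
For a positive proportion of the rational numbers $t$, ordered by height:
\begin{enumerate}
\item the motive $M_t$ has Galois group $G_2$ and is automorphic over $\Q$;
\item the function $L(M_t,s)$ is entire;
\item the representation $\Pi_t$ has rational Hecke eigenvalues, and is a weak lift of a generic cuspidal representation of $G_2(\mathbb A_\Q)$.
\end{enumerate}
Infinitely many of these $\Pi_t$ are distinct.
\end{corollary}

\noindent{\bf Chains of congruences}.

Multiplying the local eigenvalues of a rigid local system by roots of unity of $p$-power order does not change it modulo $p$. Darmon \cite{Darmon} used this to carry modularity from one rank two system to another, and the method was developed for rank two hypergeometric motives in \cite{GP} and \cite{TR}. We apply it to a family $\HH(a,b)$ of rank seven systems, in which the monodromy at $1$ has eigenvalues $a,a,a,b,b,b,(ab)^{-3}$. The system of Dettweiler and Reiter is $\HH(1,1)$.

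\begin{definition}\label{defi:chain}
Let $\xi$ be a root of unity of order $23^2$, and let $\zeta=\xi^{23}$. Set
\begin{gather*}
\HH_0=\HH(1,1),\qquad \HH_1=\HH(\zeta,\zeta^{-1}),\qquad \HH_2=\HH(\xi\zeta,\xi\zeta^{-1}),\\
\HH_3=\HH(i\xi\zeta,-i\xi\zeta^{-1}),\qquad \HH_4=\HH(i,-i).
\end{gather*}
\end{definition}

Automorphy will travel from right to left along the congruences
\[
\HH_0\overset{23}{\equiv}\HH_1\overset{23}{\equiv}\HH_2\overset{2}{\equiv}\HH_3\overset{23}{\equiv}\HH_4\overset{7}{\equiv}\text{an induced representation}.
\]
The shape of this chain is explained by three facts.
\begin{enumerate}[(I)]
\item A $7$-cycle is a regular unipotent matrix in characteristic $7$. For this reason $\HH_4$ is induced modulo $7$ from the Chebyshev cover of degree $7$, whose fibres over $(0,1)$ are totally real.
\item To pass from $(i,-i)$ to $(1,1)$ one must work modulo $2$, where an orthogonal representation of dimension seven is reducible. The root of unity $\xi$ destroys self-duality and restores irreducibility. (Auxiliary primes protect residual images in a similar way in \cite{KW}.)
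\item The three middle steps take place at $p=2$, or over a field containing the $p$-th roots of unity. Thorne's theorem \cite{Th2} allows this, but only for potentially crystalline representations with matching ramification. The root of unity $\zeta$ makes the ramification match, and a $p$-adic approximation removes the crystalline hypothesis.
\end{enumerate}

We do not prove the conjecture for every $t$. The condition $0<t<1$ comes from (I), the integer $D$ guarantees that our representations are ordinary at $2$, $7$ and $23$, and $\Omega$ contains the fibres with small residual image. We have not computed $D$.

Section~\ref{section:guide} constructs the systems $\HH(a,b)$ and describes their congruences and ramification. Section~\ref{section:images} studies their residual images. Section~\ref{section:automorphy} proves Theorem~\ref{thm:main} and its corollary. The lifting theorem needed in (III) is proved in Appendix~\ref{appendix}.

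\section{A guide to the motives $\HH(a,b)$}\label{section:guide}

For each prime $p$ we fix an isomorphism $\Qp\simeq\mathbb C$. We write $\Gal_K$ for the absolute Galois group of $K$, $\epsilon$ for the $p$-adic cyclotomic character (of Hodge--Tate weight $-1$) and $\overline\rho$ for the semisimplified reduction of $\rho$. CM fields are imaginary, with maximal real subfield $K^+$ and complex conjugation $c$. A seven-dimensional representation of the Galois group of a CM field is \emph{polarized} if it is unramified almost everywhere and $\rho^c\simeq\rho^\vee\otimes\epsilon^{-6}$.

\subsection{Monodromy representations}
Let $k$ be any field and let $a,b\in k^\times$.

\begin{definition}
The pair $(a,b)$ is \emph{generic} if none of $a$, $b$, $ab$ equals $-1$. A \emph{triple of shape $(a,b)$} consists of matrices $A_0,A_1,A_\infty\in\GL_7(k)$ with product $1$, such that:
\begin{itemize}
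\item $A_0$ preserves a flag with graded pieces of dimensions $4,3$, on which it acts by $-1,1$;
\item $A_1$ preserves a flag with graded pieces of dimensions $3,3,1$, on which it acts by $a,b,(ab)^{-3}$;
\item $A_\infty$ is unipotent.
\end{itemize}
\end{definition}

In characteristic zero these triples belong to the odd family in Simpson's list \cite{Sim}. We need them in every characteristic.

\begin{theorem}\label{thm:rigid}
If $(a,b)$ is generic, there is a triple of shape $(a,b)$ over $k$, and it is unique up to isomorphism. It is absolutely irreducible, and $A_\infty$ is conjugate to $J_7$.
\end{theorem}

\begin{proof}
We use middle convolution, in the form valid over any field \cite[\S\S2--4]{DR1}. Let $(A_0,A_1)$ be an absolutely irreducible pair of non-identity matrices in $\GL_n(k)$, and let $\lambda\neq0,1$. The convolution with $\lambda$ is an absolutely irreducible pair $(B_0,B_1)$ of size
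\[
\rk(A_0-1)+\rk(A_1-1)+\rk(\lambda A_0A_1-1)-n.
\]
The action of $B_j$ on $\im(B_j-1)$ is conjugate to that of $\lambda A_j$ on $\im(A_j-1)$. The action of $B_0B_1$ on $\im(B_0B_1-\lambda)$ is conjugate to that of $\lambda A_0A_1$ on $\im(\lambda A_0A_1-1)$.

Say that $A$ has type $[x_1]^{m_1}\cdots[x_r]^{m_r}$ if the kernel of $(A-x_1)\cdots(A-x_l)$ has dimension $m_1+\cdots+m_l$ for all $l$. The first two symbols may be interchanged when $x_1\ne x_2$. Suppose that $A_0A_1$ is unipotent and that the dimensions of the fixed spaces of $A_0$ and $A_1$ add up to $n-1$. Given $s_0,s_1\in k^\times$ with $s_0s_1\neq1$, take $\lambda=(s_0s_1)^{-1}$ and form the pair $(s_0B_0,s_1B_1)$. It has size $n+1$ and unipotent product. If $A_j$ has type $[1]^m[x_2]^{m_2}\cdots$, with $m\geq0$, then $s_jB_j$ has type $[s_j]^{m+1}[x_2/s_{1-j}]^{m_2}\cdots$. Put $w=-ab$. Starting from the pair $(w,w^{-1})$, this operation can be applied six times:
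\[
\begin{array}{|c|c|l|l|}
\hline
n&(s_0,s_1)&\text{type of }A_0&\text{type of }A_1\\
\hline
1& &{[w]}&{[w^{-1}]}\\
2&(1,w)&{[1][1]}&{[w][w^{-1}]}\\
3&(w,1)&{[w]^2[1]}&{[1][1][w^{-2}]}\\
4&(1,w)&{[1]^2[1]^2}&{[w]^2[1][w^{-2}]}\\
5&(w,1)&{[w]^3[1]^2}&{[1]^2[1]^2[w^{-3}]}\\
6&(1,-b)&{[1]^3[a]^3}&{[-b]^3[1]^2[w^{-3}]}\\
7&(-1,a)&{[-1]^4[1]^3}&{[a]^3[b]^3[(ab)^{-3}]}\\
\hline
\end{array}
\]
The last row gives an absolutely irreducible triple $T$ of shape $(a,b)$.

Let $T'$ be any triple of this shape, and let $W=\Hom_k(T,T')$. For $s\in\{0,1,\infty\}$, the operator $f\mapsto A_s'f-fA_s$ sends maps that respect the flags to maps that vanish on the graded pieces (use full flags at $\infty$). Its kernel therefore has dimension at least $4^2+3^2=25$, $3^2+3^2+1=19$ and $7$ respectively. By Scott's inequality \cite{Scott}, the sum of the three dimensions is at most $49+h+h'$, where $h$ and $h'$ are the dimensions of the invariants of $W$ and $W^\vee$. Since $51>49$, there is a non-zero morphism between $T$ and $T'$ in one direction, and it is an isomorphism. For $T'=T$ the upper bound is $51$. Hence the centralizer of $A_\infty$ has dimension $7$, and $A_\infty$ has a single Jordan block.
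\end{proof}

\subsection{Geometric realization}
From now on $N=4\cdot23^2$, $F=\Q(\zeta_N)$, and $(a,b)$ is one of the five pairs of Definition~\ref{defi:chain}. All five are generic. The construction above is a sequence of six convolutions and twists by characters of order dividing $N$. It corresponds to a family $X\to U$ of affine sixfolds
\[
y^N=\prod_{l=1}^7x_l^{e_l}(x_l-1)^{f_l}\prod_{l=1}^6(x_{l+1}-x_l)^{g_l},\qquad x_7=t,
\]
with suitable exponents, on which all the $x_l$, $x_l-1$ and $x_{l+1}-x_l$ are inverted. The group $\mu_N$ acts on $y$. Let $\chi$ be a fixed faithful character of $\mu_N$.

\begin{theorem}[Katz]\label{thm:katz}
The $\chi$-part of the compactly supported $p$-adic cohomology of $X\to U$ is concentrated in degree $6$, and is lisse on $U$ over $\Z[\zeta_N,1/Np]$. Its weight $6$ quotient $\HH(a,b)$ is lisse, and its geometric monodromy is the triple of shape $(a,b)$.
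\end{theorem}
\begin{proof}
See \cite[Theorems 8.3.5 and 8.4.1]{Katz}, and also \cite[\S2]{DR2}.
\end{proof}

For $t\in U(\Q)$ we denote the fibre of $\HH_j$ at $t$ by
\[
\rho_{j,p}:\Gal_F\to\GL_7(\Qp).
\]

\begin{proposition}\label{prop:compatible}
For all but finitely many $t$, the semisimplifications of the $\rho_{j,p}$ belong to a weakly compatible system in the sense of \cite[\S5.1]{BLGGT}. It is polarized and pure of weight $6$, with Hodge--Tate weights $0,\ldots,6$ at every embedding.
\end{proposition}

\begin{proof}
The traces of the powers of Frobenius on $H^6_c(X_t)^\chi$ are character sums independent of $p$, and the weight $6$ part is singled out by absolute values. This gives compatibility. Since $X_t$ is defined over $\Q$, conjugation by $c$ replaces $\chi$ by $\overline\chi$. It thus replaces the Frobenius eigenvalues by their complex conjugates, and purity gives the polarization.

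The weight $6$ quotient embeds in the cohomology of an equivariant smooth compactification of $X_t$. So it is de Rham, it is crystalline outside a fixed finite set, and its Hodge--Tate weights are given by Hodge numbers. Over a dense open subset of $U$, the weight $6$ quotients for all faithful $\chi$ make up a polarizable variation of Hodge structure. Let $\mathsf N$ be the logarithm of its monodromy at $\infty$. It has type $(-1,-1)$ on the limit mixed Hodge structure \cite{Sch}, and $\mathsf N^6\neq0$ on each eigenspace. Hence the Hodge filtration of each eigenspace jumps at each of $0,\ldots,6$.
\end{proof}

We put the excluded values of $t$ into $\Omega$. By Schur's lemma, $\rho_{0,p}$ is a twist of $V_{t,p}\otimes\epsilon^{-3}$ restricted to $\Gal_F$. Comparing determinants shows that the twist has finite order.

\subsection{Congruences}

\begin{lemma}\label{lemma:congruence}
In each of the following lists the representations are twists of one another:
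\[
\overline\rho_{0,23},\ \overline\rho_{1,23},\ \overline\rho_{2,23};\qquad\quad \overline\rho_{2,2},\ \overline\rho_{3,2};\qquad\quad \overline\rho_{3,23},\ \overline\rho_{4,23}.
\]
\end{lemma}

\begin{proof}
Intersecting the flags with a stable lattice shows that the reduction of a triple of shape $(a,b)$ has shape $(\overline a,\overline b)$. The reduced pairs in the three lists are $(1,1)$, $(\xi\zeta,\xi\zeta^{-1})$ and $(i,-i)$, and they are generic. By Theorem~\ref{thm:rigid} the reduced sheaves in each list are geometrically irreducible and geometrically isomorphic. So they differ by characters of $\Gal_F$.
\end{proof}

Let $T_7$ be the Chebyshev polynomial, with $T_7(\cos\vartheta)=\cos7\vartheta$, and put $f=(1+T_7)/2$. The map $f$ is totally ramified at $\infty$. Above each of $0$ and $1$ it has three double points and one simple point, namely $-1$ and $1$ respectively. Its Galois closure is defined over $\Q(\zeta_7)$ and has dihedral group of order $14$.

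\begin{lemma}\label{lemma:chebyshev}
Suppose that $f-t$ is irreducible over $F$, with root $z$, and let $M=F(z)$. Then
\[
\overline\rho_{4,7}\simeq\eta\otimes\Ind_M^F\kappa,
\]
where $\eta$ is a character of $\Gal_F$ and $\kappa$ is the quartic Kummer character of an element of $\Q(z)^\times$.
\end{lemma}

\begin{proof}
Work with coefficients in $\overline\F_7$. Let $\mathcal L$ be the Kummer sheaf of $1-z$ with monodromy $-i$ at $z=1$, and hence $i$ at $\infty$. Let $\mathcal K$ be the Kummer sheaf of $t^2(1-t)$ with monodromy $-1,i,i$ at $0,1,\infty$. The monodromy of $\mathcal K\otimes f_*\mathcal L$ at $0$ and at $1$ is semisimple, of types $[-1]^4[1]^3$ and $[i]^3[-i]^3[1]$. At infinity $A_\infty^7=i^7\cdot i=1$, so $A_\infty$ is unipotent. This is a triple of shape $(i,-i)$, and we conclude as in Lemma~\ref{lemma:congruence}.
\end{proof}

\subsection{Ramification}
Let $S$ be the set of primes dividing the denominator of $t$. We say that a $p$-adic representation has \emph{maximal monodromy} at $v\nmid p$ if the image of inertia contains a conjugate of $J_7$.

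\begin{lemma}\label{lemma:ramification}
There is an integer $d\geq1$, independent of $t$ and $j$, such that the following holds for every finite place $v\nmid p$ of $F$.
\begin{enumerate}
\item If $v\nmid N$, $v(t)\geq0$ and $j\neq0$, then inertia at $v$ has finite image under $\rho_{j,p}$.
\item If $v\nmid N$ and $v(t)<0$, then $\rho_{j,p}$ has maximal monodromy at $v$.
\item If $v\mid N$ and $46^d$ divides the denominator of $t$, then $\rho_{j,7}$ has maximal monodromy at $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $v\nmid Np$, the sheaf is lisse on $U$ over $\Om_{F,v}$. By Abhyankar's lemma (compare \cite{Beck}), inertia acts trivially unless $t$ meets some $s\in\{0,1,\infty\}$ modulo $v$. In that case its image is topologically generated by a conjugate of $A_s^m$, where $m>0$ is the intersection number. The matrix $A_0$ has order $2$. For $j\ne0$ the numbers $a,b,(ab)^{-3}$ are distinct, so $A_1$ has finite order. This proves (1) and (2).

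Let $v\mid N$, and let $Y\to U_{F_v}$ be a finite \'etale cover trivializing the reduction of a lattice in the $7$-adic sheaf. By Puiseux's theorem $Y$ has a point over $K((u))$, where $K/F_v$ is finite and $1/t=u^e$. Algebraic series converge near the origin. So after rescaling $u$, with $1/t=(\varpi^ru)^e$ for a uniformizer $\varpi$ of $K$, this point is defined over $B=\Om_K[[u]][1/\varpi u]$.

On $\Spec B$ the sheaf has pro-$7$ monodromy, and is therefore tame. By Abhyankar's lemma, inertia at the closed point of $\Spec\Om_K[[u]]$ acts through two commuting matrices $\gamma_u$ and $\gamma_\varpi$. Here $\gamma_u=\exp\mathsf N$ with $\mathsf N$ regular nilpotent, so $\gamma_\varpi=\alpha\exp(c_1\mathsf N+\cdots+c_6\mathsf N^6)$ for some scalars $\alpha,c_l$. A value of $t$ with $v(t)$ sufficiently negative gives a point $u_0$ with $v(u_0)>0$. The image of its inertia group contains $\gamma_u^m\gamma_\varpi^{m'}$, where $m,m'$ are positive integers with $m/m'=v(u_0)/v(\varpi)$. This matrix has a single Jordan block unless $m/m'=-c_1$, which fails once $v(u_0)$ is large. A power of it is unipotent, by Grothendieck's monodromy theorem.
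\end{proof}

We set $D=7\cdot46^d$, and assume from now on that $D$ divides the denominator of $t$. In particular $S$ contains $2$, $7$ and $23$.

\section{Residual images}\label{section:images}

We use the following notion, which allows $p$ to divide the dimension. It is \cite[Definition 2.20]{Th2}, with the last condition in the equivalent form given in the appendix to \cite{Th1}.

\begin{definition}
Let $k=\overline\F_p$. A finite subgroup $H\subset\GL_7(k)$ is \emph{adequate} if $H^1(H,k)=0$, $H^1(H,\mathfrak{gl}_7/k)=0$, and the semisimple elements of $H$ span $\mathfrak{gl}_7$.
\end{definition}

Adequate groups are irreducible. For $p\geq17$ the converse holds, by the theorem of Guralnick, Herzig, Taylor and Thorne in that appendix.

By Hilbert's irreducibility theorem we may enlarge the thin set $\Omega$ so that, for $t\notin\Omega$, the image of $\Gal_{F(\zeta_7)}$ contains the geometric monodromy group of the cover $f$ and of each of the reduced sheaves in Lemmas~\ref{lemma:congruence} and~\ref{lemma:chebyshev}. This fixes $\Omega$, and we assume that $t\notin\Omega$.

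\begin{proposition}\label{prop:adequate}
Let $\overline\rho$ be one of the representations in Lemma~\ref{lemma:congruence}. Then $\overline\rho(\Gal_L)$ is adequate for every finite solvable Galois extension $L/F$.
\end{proposition}

\begin{proof}
Let $\Gamma$ be the geometric monodromy group. The group $H=\overline\rho(\Gal_L)$ normalizes $\Gamma$, and it contains every perfect subgroup of $\Gamma$.

Let $p=23$, and let $\Gamma^+$ be the normal subgroup of $\Gamma$ generated by its elements of order $23$. It acts semisimply and contains a conjugate of $J_7$, so it is irreducible. It is therefore adequate, and has no quotient of order $23$. Hence it is perfect. It follows that $H$ is irreducible, and so adequate.

Let $p=2$. By Theorem~\ref{thm:rigid}, $\Gamma$ is an irreducible subgroup of $\GL_7(\F_2(\xi))$. The degree of $\F_2(\xi)$ is odd, because $2$ has order $11$ modulo $23$. An imprimitive group of degree $7$ maps to $S_7$ with kernel of odd order. As $A_\infty$ has order $8$ and $S_7$ has no such element, $\Gamma$ is primitive. The matrix $A_1^{23}$ is conjugate to $\zeta\cdot\mathrm{diag}(1,\ldots,1,\zeta^{-7})$, so projectively it is a homology of order $23$.

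By Wagner's theorem \cite{Wag}, a finite primitive linear group of degree $n\geq5$ that contains, up to scalars, a homology of order greater than $2$ has $\SL_n(q)$ or $\mathrm{SU}_n(q)$ as a normal subgroup, for some power $q$ of the characteristic. The traces of $\mathrm{SU}_7(q)$ generate a field of even degree, so only $\SL_7(q)$ can occur. Its normalizer is $k^\times\GL_7(q)$. Thus $23\mid q-1$, the commutator subgroup of $\Gamma$ is $\SL_7(q)$, and
\[
\SL_7(q)\subset H\subset k^\times\GL_7(q).
\]
The first inclusion has odd index. Now $\mathfrak{gl}_7=k\oplus\mathfrak{sl}_7$ is a sum of two simple modules, and $H^1(\SL_7(q),\mathfrak{sl}_7)=0$ by \cite{CPS}. This gives the two cohomological conditions. The span of the semisimple elements is a submodule containing all diagonal matrices, so it is $\mathfrak{gl}_7$.
\end{proof}

\begin{proposition}\label{prop:adequate7}
The group $H=\overline\rho_{4,7}(\Gal_{F(\zeta_7)})$ is adequate.
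\end{proposition}

\begin{proof}
By Lemma~\ref{lemma:chebyshev}, $H$ is an irreducible monomial group. It is an extension of the dihedral group $\Delta$ of order $14$ by a diagonal group $A$ of order prime to $7$. The group $A$ is not scalar, since $H$ spans a space of dimension $49>14$. As $\Delta$ permutes the seven characters of $A$ primitively, they are distinct. So $A$ spans the algebra $\mathfrak d$ of diagonal matrices, and $\mathfrak{gl}_7^A=\mathfrak d$.

A reflection acts by $-1$ on $H^1(\Z/7,k)$ and on $H^2(\Z/7,k)$. Hence $H^1(H,k)=H^1(\Delta,k)=0$. Since $\mathfrak d$ is a projective $k[\Delta]$-module, we also get
\[
H^1(H,\mathfrak{gl}_7/k)=H^1(\Delta,\mathfrak d/k)=H^2(\Delta,k)=0.
\]
The elements of $H$ above the identity or a reflection are semisimple. They span $\mathfrak{gl}_7$, because any two indices are exchanged by a reflection.
\end{proof}

\section{Automorphy}\label{section:automorphy}

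\subsection{Lifting theorems}
Let $K$ be a CM field. The letter $\pi$ will denote a regular algebraic, conjugate self-dual, cuspidal automorphic representation of $\GL_7(\mathbb A_K)$, and $r_p(\pi)$ its Galois representation. A polarized representation is \emph{automorphic} if it has the form $r_p(\pi)$. Weight $0$ corresponds to the Hodge--Tate weights $0,\ldots,6$. The word \emph{ordinary} has the meaning of \cite[\S\S1.4, 2.1]{BLGGT}; for a Galois representation it can be checked after a finite extension. We use the following facts freely.
\begin{itemize}
\item Local-global compatibility holds at all finite places \cite{Car1}, \cite{Car2}.
\item Automorphy ascends and descends along solvable Galois extensions of CM or totally real fields, provided that the representation stays irreducible \cite[Lemma 2.2.2]{BLGGT}. Such extensions can be chosen with finitely many prescribed completions, and disjoint from a given field \cite[Lemma 4.1.2]{CHT}.
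\item If $\pi$ has weight $0$ and is a twist of Steinberg at all places above $p$, then it is ordinary. If $\pi$ is ordinary then so is $r_p(\pi)$, and the converse holds when $r_p(\pi)$ is potentially crystalline (\cite{Ger}, see \cite[\S2.1]{BLGGT}).
\end{itemize}

\begin{theorem}[Geraghty, Thorne]\label{thm:ordinary}
Let $p$ be odd, with $\zeta_p\notin K$. Let $\rho:\Gal_K\to\GL_7(\Qp)$ be polarized and ordinary, with $\overline\rho(\Gal_{K(\zeta_p)})$ adequate. If $\overline\rho\simeq\overline{r_p(\pi)}$ for an ordinary $\pi$, then $\rho$ is automorphic.
\end{theorem}
\begin{proof}
See \cite[Theorem 9.1]{Th1}, and \cite[\S7]{Th2} for the present definition of adequacy.
\end{proof}

\begin{definition}
Let $S$ be a finite set of primes. A polarized representation is \emph{special at $S$} if, over some finite CM extension, it becomes isomorphic to $r_p(\pi)$, where $\pi$ has weight $0$ and is a twist of Steinberg at every place above $S$.
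\end{definition}

The next result puts no restriction on $p$ or on the roots of unity in $K$.

\begin{theorem}\label{thm:special}
Suppose that $S$ contains $p$ and at least one other prime. Let $\rho,\rho':\Gal_K\to\GL_7(\Qp)$ be special at $S$, with finite inertia images at all places not above $S$. Assume that $\overline\rho$ is a twist of $\overline\rho'$, and that $\overline\rho(\Gal_L)$ is adequate for every finite solvable Galois extension $L/K$. If $\rho'$ is automorphic, so is $\rho$.
\end{theorem}
\begin{proof}
See Appendix~\ref{appendix}.
\end{proof}

\subsection{Potential automorphy}
As in \cite{BLGHT}, we obtain ordinarity from Steinberg components. These can be detected with a different coefficient prime.

\begin{proposition}\label{prop:special}
Each $\rho_{j,p}$ is irreducible and special at $S$. In particular it is ordinary when $p\in S$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lemma:ramification} there is a place $v\nmid p$ with maximal monodromy: take $v\mid7$ if $p\neq7$, and $v\mid 2$ otherwise. A Frobenius element at $v$ has eigenvalues $\alpha,q\alpha,\ldots,q^6\alpha$, where $q$ is the norm of $v$. On a subrepresentation of dimension $n>0$ it has the first $n$ of them. The determinant of this subrepresentation is an algebraic Hecke character of weight $6n$, so $|\alpha|=q^{(7-n)/2}$. The same formula holds for the whole space, which forces $n=7$.

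The polarization of an irreducible representation of odd dimension is symmetric. Thus the system of Proposition~\ref{prop:compatible} is irreducible, regular and totally odd. By \cite[Theorem 5.4.1]{BLGGT}, such a system becomes automorphic over a finite CM extension. Parts (2) and (3) of Lemma~\ref{lemma:ramification} show that the resulting $\pi$ is a twist of Steinberg above $S$.
\end{proof}

\subsection{The chain}
From here on we assume also that $0<t<1$. We say that $\HH_j$ is automorphic at $t$ if $\rho_{j,p}$ is automorphic for one prime $p$, or equivalently for all of them.

\begin{theorem}\label{thm:H4}
The system $\HH_4$ is automorphic at $t$.
\end{theorem}

\begin{proof}
Keep the notation of Lemma~\ref{lemma:chebyshev}. All roots of $f-t$ are real, so $M$ and its Galois closure are CM fields. We have $\kappa^c=\kappa^{-1}$, and $\overline\epsilon^{\,6}=1$. The polarization then shows that $\Ind\kappa^{-1}$ is isomorphic to its twist by $\eta\eta^c$. Taking determinants gives $(\eta\eta^c)^7=1$, so $\eta\eta^c=1$ in characteristic $7$. Hence $\overline\rho_{4,7}=\Ind_M^F\overline\theta$ with $\overline\theta\,\overline\theta^c=1$.

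Choose a solvable CM extension $K/F$ that is linearly disjoint from the field generated by $\zeta_7$, the roots of $f-t$ and the splitting field of $\overline\rho_{4,7}$, and such that the places of $K^+$ above $7$ split completely in $MK$. Above each of them choose a place of $K$, and label the places of $MK$ above that one as $w_0,\ldots,w_6$. By \cite[Lemma A.2.5]{BLGGT} there is a de Rham character $\theta$ of $\Gal_{MK}$ with $\theta\theta^c=\epsilon^{-6}$, whose Hodge--Tate weights equal $l$ at $w_l$ and $6-l$ at $w_l^c$. After multiplying by a Teichm\"uller lift, we may assume that it reduces to $\overline\theta$.

The representation $r=\Ind_{MK}^K\theta$ is polarized, ordinary and potentially crystalline. Over a cyclic CM extension of $K$, the extension $MK/K$ becomes cyclic of degree $7$. There $r$ is still irreducible, as the conjugates of $\theta$ have different weights, and it is automorphic by cyclic induction \cite{AC}. By descent $r=r_7(\pi)$ for an ordinary $\pi$ over $K$. Propositions~\ref{prop:adequate7} and~\ref{prop:special} allow us to apply Theorem~\ref{thm:ordinary} to $\rho_{4,7}$ over $K$. We then descend to $F$.
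\end{proof}

\begin{theorem}\label{thm:H1}
The systems $\HH_3$, $\HH_2$ and $\HH_1$ are automorphic at $t$.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:special} three times, taking for $(\rho',\rho)$ the pairs
\[
(\rho_{4,23},\rho_{3,23}),\qquad(\rho_{3,2},\rho_{2,2}),\qquad(\rho_{2,23},\rho_{1,23}).
\]
Its hypotheses hold by Proposition~\ref{prop:special}, Lemma~\ref{lemma:ramification}(1), Lemma~\ref{lemma:congruence} and Proposition~\ref{prop:adequate}.
\end{proof}

The last congruence changes the monodromy at the primes dividing $t-1$. To use Theorem~\ref{thm:ordinary} we must first move to a field that does not contain $\zeta_{23}$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $p=23$ and $\rho=\rho_{1,23}$. The dual of the triple of shape $(\zeta,\zeta^{-1})$ has the same shape. So $\rho^\vee\simeq\rho\otimes\mu$ for a character $\mu$. Put $\nu=\mu^3\det\rho$. Then $\nu^2=\mu^{-1}$ and $\nu^7=\det\rho$. Hence $\sigma=\rho\otimes\nu^{-1}$ is self-dual with trivial determinant, and $\nu\epsilon^3$ has finite order.

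Suppose that a twist $\sigma\otimes\psi$ is also self-dual with trivial determinant. Then $\psi^7=1$ and $\sigma\otimes\psi^2\simeq\sigma$. By Proposition~\ref{prop:adequate}, $\sigma$ stays irreducible over abelian extensions, so $\psi^2=1$ and $\psi=1$. The same holds for $\overline\sigma$. Now $\sigma^c$ is a twist of $\sigma$ by the polarization, and $\overline V_{t,23}$ is a twist of $\overline\sigma$ on $\Gal_F$ by Lemma~\ref{lemma:congruence}. We conclude that
\[
\sigma^c\simeq\sigma,\qquad\overline\sigma\simeq\overline V_{t,23}|_{\Gal_F}.
\]
Thus $\sigma$ has two extensions to $\Gal_{F^+}$, and exactly one of them has trivial determinant. We denote it again by $\sigma$. By this uniqueness it is self-dual, and its reduction is $\overline V_{t,23}|_{\Gal_{F^+}}$.

By Theorem~\ref{thm:H1}, $\sigma\otimes\epsilon^{-3}$ is automorphic over $F$. It is therefore automorphic over $F^+$, and over $K=F^+(\sqrt{-7})$. The corresponding $\pi$ has weight $0$ and is a twist of Steinberg above $23$, so it is ordinary. We have $\zeta_{23}\notin K$ and $K(\zeta_{23})=F(\sqrt{-7})$, and over the latter field the residual image is adequate. The representation $V_{t,23}\otimes\epsilon^{-3}$ is ordinary by Proposition~\ref{prop:special}. By Theorem~\ref{thm:ordinary} it is automorphic over $K$. Since $K/\Q$ is abelian, it is automorphic over $\Q$. Compatibility gives the result for all $p$.
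\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:main}]
The fractions in $(0,1)$ with denominator divisible by $D$ have positive density, and thin sets have density zero. With \cite[Theorem 3.3.1]{DR2} this gives (1). Part (2) holds because $L(M_t,s)=L(\Pi_t,s)$ and $\Pi_t$ is cuspidal.

The Hecke eigenvalues are rational because the traces of $V_{t,p}$ are. By Hundley and Liu \cite{HL}, a cuspidal representation of $\GL_7$ is a weak lift of a generic cuspidal representation of $G_2$ if almost all its Satake parameters lie in $G_2$ and its partial exterior cube $L$-function has a pole at $s=1$. For $G_2$ we have $\wedge^3V=\mathrm{Sym}^2V\oplus V$. The symmetric square $L$-function of a self-dual cuspidal representation of odd degree has a pole at $1$, and the standard $L$-function does not vanish there. This proves (3). Finally, $\Pi_t$ is ramified at every prime dividing the denominator of $t$, and these primes are unbounded.
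\end{proof}

\appendix

\section{Lifting at Steinberg primes}\label{appendix}

We deduce Theorem~\ref{thm:special} from a theorem of Thorne, by approximating $\rho$ with crystalline representations. Moving in families with the help of adjoint Selmer groups is a technique of Newton and Thorne \cite{NT2}. A related ordinary lifting theorem that allows $p=2$ is proved in \cite[\S5]{BCGP}.

Following \cite[\S\S1.3--1.4]{BLGGT}, two lifts of a local residual representation \emph{connect} if they lie on a common geometric irreducible component of the generic fibre of the lifting ring. At places above $p$ one uses potentially crystalline lifts with fixed Hodge--Tate weights.

\begin{theorem}[Thorne]\label{thm:minimal}
Let $p$ be any prime and $K$ any CM field. Let $r:\Gal_K\to\GL_7(\Qp)$ be polarized, with $\overline r(\Gal_{K(\zeta_p)})$ adequate. Suppose that $\overline r\simeq\overline{r_p(\pi)}$, and that $r$ and $r_p(\pi)$ connect at every finite place. Then $r$ is automorphic.
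\end{theorem}
\begin{proof}
This is \cite[Theorem 5.1]{Th2}. The extra hypothesis made there for $p=2$ concerns only even dimensions.
\end{proof}

Let $\rho$ and $\rho'$ be as in Theorem~\ref{thm:special}, and write $\overline\rho=\overline\rho'\otimes\psi$. As $\overline\rho$ has no self-twists, $\psi\psi^c=1$. Twisting $\rho'$ by the Teichm\"uller lift of $\psi$, we may assume that $\overline\rho=\overline\rho'$. After a solvable base change we may also assume that:
\begin{itemize}
\item $K^+\neq\Q$, the extension $K/K^+$ is unramified at finite places, and each place $v$ of $K^+$ above $S$ splits as $\tilde v\tilde v^c$;
\item $\overline\rho$ and $\overline\epsilon$ are trivial at the places above $S$;
\item $\rho'=r_p(\pi')$, where $\pi'$ is an unramified twist of Steinberg above $S$;
\item $\rho$ and $\rho'$ have type $0$ in the following sense.
\end{itemize}

\begin{definition}
Let $m\geq0$. A polarized lift of $\overline\rho$, unramified outside $S$, has \emph{type $m$} if:
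\begin{enumerate}[(a)]
\item at each $\tilde v\nmid p$ above $S$, inertia acts unipotently and the monodromy is maximal;
\item at each $\tilde v\mid p$ it is conjugate to an upper triangular representation whose diagonal characters are, in order, unramified twists of $\epsilon^{-l(m+1)}$, $l=0,\ldots,6$.
\end{enumerate}
\end{definition}

Let $E/\Q_p$ be a large finite extension, with integers $\Om$. Condition (a) is open among $\Om$-valued lifts, for uniform convergence. Indeed, the eigenvalues of inertia are roots of unity of degree at most $7$ over $E$, so they lie in a finite set; and the condition $(g-1)^6\neq0$ is open. A representation with a filtration as in (b) is semistable \cite{PR}. It is crystalline when $m>0$, since no two Frobenius slopes then differ by $1$.

\begin{lemma}\label{lemma:connect}
Two lifts of type $m>0$ connect at every finite place.
\end{lemma}

\begin{proof}
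Unramified lifts connect, and by duality it is enough to treat the places $\tilde v$. If $\tilde v\mid p$, let $Z$ be the generic fibre of the crystalline lifting ring with the given weights. It is regular \cite{Kis}. If $\tilde v\nmid p$ has norm $q$, let $Z$ be the locus of lifts with unipotent inertia and Frobenius eigenvalues of the form $\alpha,q\alpha,\ldots,q^6\alpha$. Such a representation is given by $\alpha$, seven independent eigenlines, and six linear maps between consecutive lines. These data form a smooth variety, so $Z$ is again regular. In both cases it suffices to join our lifts to a common point inside $Z$.

As $\overline\rho$ is locally trivial, conjugation by an elementary matrix with entry $X$ gives a family of lifts over $\Om\langle X\rangle$. Such matrices generate $\SL_7(\Om)$, so we can join a given lift to an upper triangular one. Conjugation by $\mathrm{diag}(X^6,\ldots,X,1)$ then joins it to its diagonal. Finally we deform the unramified characters on the diagonal to the trivial one (simultaneously, if $\tilde v\nmid p$). All these families lie in $Z$, and their end point is a fixed sum of powers of $\epsilon$.
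\end{proof}

Put $m_k=(p-1)p^k$, so that $\epsilon^{m_k}\to1$.

\begin{lemma}\label{lemma:approx}
For large $k$ there are $\Om$-valued lifts $r_k$ of type $m_k$ which converge to $\rho$.
\end{lemma}

\begin{proof}
Consider polarized deformations of $\overline\rho$, unramified outside $S$, together with a stable full flag at each $\tilde v\mid p$ lifting the reduction of the flag of $\rho$. Let $\mathfrak X$ be the rigid generic fibre of their universal ring. Restricting the graded characters to inertia gives a map $\omega:\mathfrak X\to\mathcal W$, where $\mathcal W$ is the character space of $\prod_{v\mid p}(\Om_{K,\tilde v}^\times)^7$. The space $\mathcal W$ is smooth of dimension $7g$, where $g=[K^+:\Q]$. We claim that $\omega$ is \'etale at $\rho$.

We first bound the dimension of $\mathfrak X$ at $\rho$. The polarization extends $\ad\rho$ to $\Gal_{K^+}$, and each complex conjugation acts by $Y\mapsto-Y^t$ in a suitable basis. There are no invariants, so the global Euler characteristic formula gives $h^1-h^2=28g$. The space of polarized deformations of $\rho$ thus has dimension at least $28g$. Let $\mathfrak b\subset\ad\rho$ be the stabilizer of the flag at $\tilde v\mid p$. The characters of $\ad\rho/\mathfrak b$ are unramified twists of negative powers of $\epsilon$, so its local $H^0$ and $H^2$ vanish. Hence the flag lifts in at most one way, and the locus where it lifts is cut out by at most
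\[
h^1(K_{\tilde v},\ad\rho/\mathfrak b)=21[K_{\tilde v}:\Q_p]
\]
equations. It follows that $\dim_\rho\mathfrak X\geq28g-21g=7g$.

Now take a tangent vector at $\rho$ killed by $d\omega$. Viewed as a $14$-dimensional representation over $E$, it has at each $\tilde v\mid p$ a filtration with inertia acting by $1,\epsilon^{-1},\ldots,\epsilon^{-6}$ on the graded pieces. So it is semistable \cite{PR}, and defines a class in $H^1_g(K^+,\ad\rho)$. Let $L/K$ be a finite CM extension over which $\rho=r_p(\pi)$. Restriction to $L^+$ is injective, and there $H^1_g=H^1_f$ because the local components of $\pi$ are generic.

By \cite[Theorem A]{NT1}, $H^1_f(L^+,\ad\rho)=0$ provided that $\rho(\Gal_{L(\zeta_{p^\infty})})$ is enormous. This holds if the identity component of its Zariski closure is irreducible and contains a regular semisimple element \cite[\S2]{NT1}. The closure of $\rho(\Gal_L)$ is reductive. It contains a regular unipotent element by (a), since $S\neq\{p\}$. So it contains a principal $\SL_2$, and the same is true over the abelian extension $L(\zeta_{p^\infty})$. The criterion is therefore met, and the tangent vector is zero.

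The map $\widehat\Om_{\mathcal W,\omega(\rho)}\to\widehat\Om_{\mathfrak X,\rho}$ is thus surjective, and by the dimension bound it is an isomorphism. This proves the claim. By the implicit function theorem, $\omega$ identifies a neighbourhood of $\rho$ in $\mathfrak X(E)$ with a neighbourhood of $\omega(\rho)$ in $\mathcal W(E)$. Let $r_k$ be the preimage of $(\epsilon^{-l(m_k+1)})_l$. It satisfies (b) by construction, and (a) by openness.
\end{proof}

Let $G$ be the unitary group in seven variables for $K/K^+$ that is compact at infinity and quasi-split at all finite places. Choose a level which is hyperspecial outside $S$ and Iwahori above $p$. At the other places above $S$ take subgroups of the Iwahori subgroups, small enough to make the level neat. Let $\mathcal S_m$ be the ordinary part of the module of $\Om$-valued automorphic forms on $G$ of this level and of weight $(6m,\ldots,m,0)$ at the places $\tilde v\mid p$, as in \cite[\S2]{Ger}. It is finite and free over $\Om$, and the Hecke operators at split places outside $S$ act on it.

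By base change and descent \cite{Lab}, an eigensystem in $\mathcal S_m$ with residual representation $\overline\rho$ gives an automorphic lift that is unramified outside $S$ and satisfies (b). Conversely, $\pi'$ occurs in $\mathcal S_0$. An automorphic lift of type $m>0$ comes from a form that is unramified and ordinary above $p$, so it occurs in $\mathcal S_m$.

\begin{lemma}\label{lemma:hida}
Every sequence of eigensystems of the $\mathcal S_{m_k}$ has a subsequence converging uniformly to an eigensystem of $\mathcal S_0$. Every eigensystem of $\mathcal S_0$ is the limit of such a sequence.
\end{lemma}

\begin{proof}
Hida's independence of the weight gives Hecke equivariant isomorphisms
\[
\mathcal S_{m_k}/p^k\simeq\mathcal S_0/p^k
\]
(see \cite[\S2]{Ger}). We recall the reason, which is the same for all $p$. The ordinary part does not change when the Iwahori level is deepened to matrices that are triangular modulo $p^k$. At that level the coefficient module modulo $p^k$ projects onto its lowest weight line, on which the level acts trivially. The rescaled operator $U_p$ is nilpotent on the forms with values in the kernel of this projection.

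In particular the ranks are equal, and after enlarging $E$ all the eigensystems take values in $\Om$. Modulo $p^k$, an eigensystem of $\mathcal S_{m_k}$ factors through the Hecke algebra of $\mathcal S_0$, which is finite over $\Om$. The first claim follows by compactness. For the second, take an operator that separates the eigensystems of $\mathcal S_0$, and note that its characteristic polynomial on $\mathcal S_{m_k}$ converges to the one on $\mathcal S_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:special}]
By Lemma~\ref{lemma:hida} there are automorphic representations $r_k'$, coming from $\mathcal S_{m_k}$, whose traces converge uniformly to the trace of $\rho'$. Since $\overline\rho$ is absolutely irreducible, they converge to $\rho'$ after conjugation. For large $k$ they therefore have type $m_k$. By Lemma~\ref{lemma:connect} and Theorem~\ref{thm:minimal}, the lifts $r_k$ of Lemma~\ref{lemma:approx} are automorphic, so they occur in $\mathcal S_{m_k}$. By Lemma~\ref{lemma:hida} their limit $\rho$ occurs in $\mathcal S_0$, and is automorphic. Solvable descent completes the proof.
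\end{proof}

\end{document}
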